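\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.05in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{main}{Main Theorem}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\cp}{\mathbb{CP}}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[1]{\smallskip\noindent\textsl{#1}}

\begin{document}
\title[Nodal symplectic surfaces in del Pezzo surfaces]{On the symplectic isotopy problem for nodal curves in del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in a symplectic $4$-manifold diffeomorphic to a del Pezzo surface, an irreducible nodal symplectic surface with positive first Chern number is determined up to symplectic isotopy by its homology class and its genus. This is Shevchishin's isotopy conjecture for $S^2\times S^2$ and for $\cp^2$ blown up in at most eight points. The main tool is a maximum principle which carries an isotopy class past pseudoholomorphic curves with multiple components.
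\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Severi asserted, and Harris \cite{Ha} proved, that irreducible nodal plane curves of given degree and genus form a connected family. The symplectic isotopy problem asks whether such a statement survives when the complex structure is forgotten. A \emph{nodal symplectic surface} in a symplectic $4$-manifold is a closed immersed symplectic surface whose only singularities are positive transversal double points. It is \emph{irreducible} if its normalization is connected, and its genus is that of the normalization. An \emph{isotopy} will always mean an isotopy through nodal symplectic surfaces. Shevchishin proposed the following, see \cite[\S2.1]{Sh2}.

\begin{conj}
Let $\Sigma_0,\Sigma_1$ be irreducible nodal symplectic surfaces of the same genus and the same homology class $A$ in a closed symplectic $4$-manifold $X$. If $c_1(X)\cdot A>0$, they are isotopic.
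\end{conj}

Unless the surfaces are exceptional spheres, $X$ must be rational or ruled. After Gromov's work \cite{Gro} on lines and conics, embedded surfaces in $\cp^2$ were treated by Sikorav \cite{Sik} in degree $3$, by Shevchishin \cite{Sh1} up to degree $6$, and by Siebert and Tian \cite{ST} up to degree $17$. The last paper also covers embedded surfaces of degree at most $7$ over the base of a Hirzebruch surface. Barraud \cite{Ba} settled nodal spheres in $\cp^2$. From his solution of the local Severi problem, Shevchishin \cite{Sh2} deduced the conjecture for genus at most $4$ in $\cp^2$ and at most $2$ in its one-point blow-up. Very recently Li, Li and Sun \cite{LLS} proved it for $\cp^2$ in general; they credit the embedded case to a preprint of Gu. Our result is

\begin{main}
Let $X$ be $S^2\times S^2$ or $\cp^2\#k\overline{\cp}{}^2$ with $k\le 8$, and let $\omega$ be any symplectic form on $X$. Then two irreducible nodal symplectic surfaces of the same genus and the same homology class $A$ with $c_1(X)\cdot A>0$ are isotopic.
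\end{main}

There is no restriction on the size of $A$, on the genus or on the number of nodes. In particular, such a surface is isotopic to every irreducible nodal algebraic curve with the same invariants. The irreducibility of Severi varieties enters the proof only in genus zero, where it is due to Testa \cite{Te}.

We do not settle the conjecture for $k\ge9$. There curves with $c_1\le0$ occur for generic almost complex structures, and our main estimate breaks down. For irrational ruled surfaces the conjecture needs a correction, see the last remark of the paper.

\subsection{Scheme of the proof}
Following \cite{Sh1,Sh2}, we make the surface pseudoholomorphic and move the almost complex structure along a generic path $J_t$ to an integrable one. The local theorem of \cite{Sh2} recovers the isotopy class from any \emph{reduced} limit curve. The difficulty lies in the limits with multiple components.

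We do not try to describe the curves near such a limit $D$. Instead we maximize over them a function of the form
\[
at-(\text{squared distance to }D)+\eps\log(\text{separation of the sheets}).
\]
The last term keeps the maximum away from multiple curves. At an interior maximum there is a Lagrange multiplier, a section $\zeta$ of the canonical bundle of $X$ along the curve. Unfolding a cusp and opening a node show that $\zeta$ is continuous on a connected nodal model of the curve. Positivity of $c_1$ then bounds $\zeta$ uniformly near $D$, which is impossible when $a$ is large. So the maximum is attained at the latest allowed time. This is Section 1.

In Section 2 we show that algebraic curves of positive genus on a general del Pezzo surface degenerate to integral curves of smaller genus. Hence every surface in question is a smoothing of a nodal sphere. In Section 3 we show that neither the sphere nor the choice of the smoothed nodes matters.

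\section{Continuation past multiple components}

\subsection{Degenerations and generic paths}
Let $(X,\omega)$ be as in Main Theorem and put $c(A)=c_1(X)\cdot A$. By the classification of symplectic forms on rational surfaces \cite{LL,Sa}, every del Pezzo surface diffeomorphic to $X$ can be identified with $X$ so that $\omega$ is K\"ahler. We fix such a complex structure $J_1$, general in moduli.

Almost complex structures are smooth and $\omega$-tame. A \emph{curve} is an effective pseudoholomorphic cycle, and curves converge as currents. A \emph{maximal nodal deformation} $D^\dag$ of a reduced curve $D$ is a nodal curve obtained by a small perturbation of the structure and of the normalization map of $D$. We use the following result of Shevchishin \cite[Proposition 2.3 and Theorem 2.4]{Sh2}; see also \cite[Theorem 6.1]{LLS}.

\begin{prop}\label{local}
The curve $D^\dag$ is unique up to isotopy, and so is its smoothing at a given set of nodes. Every nodal curve sufficiently close to $D$, holomorphic for a sufficiently close structure, is isotopic near $D$ to a smoothing of some nodes of $D^\dag$.
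\end{prop}

Fix an irreducible nodal symplectic surface $\Sigma$ of genus $g$ with $c(\Sigma)>0$.

\begin{defi}
A reduced curve $D$ is a \emph{degeneration} of $\Sigma$ if $\Sigma$ is isotopic to the smoothing of $D^\dag$ at some set of nodes. We choose such a set and call its elements the \emph{smoothed nodes}.
\end{defi}

Proposition \ref{local} has three immediate consequences.
\begin{itemize}
\item[(D1)] A reduced limit of degenerations of $\Sigma$ is a degeneration of $\Sigma$.
\item[(D2)] A degeneration remains one under small deformations of the structure and of the normalization map.
\item[(D3)] Suppose that a smoothed node comes from two smooth transversal branches of $D$. Then (D2) also holds for deformations which join these two branches into an annulus.
\end{itemize}

Choose $J_0$ making $\Sigma$ holomorphic, and a generic path $J_t$ from $J_0$ to $J_1$. The transversality theorems, see \cite[Sections 2 and 3]{Sh1}, give the following.
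\begin{itemize}
\item[(G1)] The pairs $(t,f)$, where $0<t<1$ and $f$ is the normalization of a reduced $J_t$-curve, form countably many transversally cut out manifolds $M$. For irreducible curves $C$ of genus $h$, the real dimension is $2(c(C)+h-1)+1$.
\item[(G2)] The maps for which $df$ has $\kappa$ zeros, counted with multiplicity, form a countable union of strata of codimension $\ge2\kappa$ in $M$. Those among them with a singularity other than a node or an ordinary cusp have codimension $\ge2\kappa+2$.
\end{itemize}

\begin{lem}\label{fano}
For $0<t\le1$ every irreducible $J_t$-curve $C$ has $c(C)\ge1$. If $c(C)=1$, then $C$ is an exceptional sphere, or else $c_1(X)^2=1$ and $C$ is an embedded torus or a sphere with one node in the anticanonical class.
\end{lem}

\begin{proof}
This is classical for $t=1$. For $t<1$, (G1) and adjunction give $C^2\ge 2h-2+c(C)\ge -c(C)$. If $c(C)\le0$, then $C^2\ge0$. Since $b^+=1$, $c_1^2>0$ and $c_1\cdot\omega>0$, the light cone lemma gives $c(C)>0$, a contradiction. If $c(C)=1$, then $C^2=2p_a(C)-1$ and $C^2c_1^2\le1$. Cusps on such a sphere are excluded by (G2).
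\end{proof}

The aim of this section is

\begin{thm}\label{cont}
Some reduced $J_1$-holomorphic curve is a degeneration of $\Sigma$.
\end{thm}

Let $Z^\circ$ be the set of pairs $(t,C)$ where $0<t<1$ and $C$ is a $J_t$-holomorphic degeneration of $\Sigma$. It is non-empty by automatic transversality \cite{HLS}. Its closure $Z$ is compact by Gromov's theorem. By (D1), every reduced curve in $Z$ is a degeneration of $\Sigma$.

\subsection{A uniform estimate}
Fix $(t_0,D)\in Z$ with $t_0>0$, and write $D=\sum m_iD_i$. We say that $D$ has \emph{type I} if $c(D_i)\ge2$ for some $i$, and \emph{type II} otherwise.

Near a smooth point of $\supp D$ on each $D_i$, choose coordinates $(z,w)$, depending smoothly on $t$, such that the discs $\{z=\mathrm{const}\}$ are $J_t$-holomorphic and transversal to $D_i$. If $D$ has type II and $D_1$ is rational, then $D_1$ is regular and rigid, so it extends to a unique family $R_t$ of rational $J_t$-curves. In this case we require $R_t=\{w=0\}$.

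Let $\Delta_i$ be a generic one of these discs and $x_i$ its point on $D_i$. In type II we take $x_1$ in a non-empty open set specified in the proof of Proposition \ref{est}. After a real affine change of $z$, with coefficients depending on $(w,t)$, we have $\Delta_i=\{z=0\}$ and $dz$ is complex linear along $\Delta_i$. Thus
\begin{equation}\label{dz}
\bar\partial z=O(|z|).
\end{equation}
Pulling $J_t$ back by a family of diffeomorphisms, we may assume that the coordinates do not depend on $t$. We work in a thin neighborhood $W$ of $\supp D$, in which $\Delta=W\cap\bigcup\Delta_i$ is closed. A curve near $D$ meets $\Delta_i$ in $m_i$ points, counted with multiplicity, and each of its components meets $\Delta$.

Let $K$ be the bundle of $(2,0)$-forms. In dimension four, every real $3$-form is the real part of a unique $(2,1)$-form, that is, of a $K$-valued $(0,1)$-form. Define $\D$ on sections $\Theta$ of $K$ by
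\[
\re\D\Theta=d\re\Theta .
\]
Then $\D=\nabla^{0,1}+R$, where $\nabla$ is a Hermitian connection and $R$ is real linear of order zero. So $\D$ pulls back under any pseudoholomorphic map.

Put $L=K\otimes\mathcal O(\Delta)$. A section $\sigma$ of $L$ is a section $\zeta$ of $K$ with a simple pole along $\Delta$, and $\sigma=z\zeta$ near $\Delta$. By \eqref{dz}, $\D$ induces an operator on $L$ which differs from $\nabla^{0,1}$ by a bounded term of order zero. For a stable map $u:S\to W$ we consider sections $\sigma$ of $u^*L$ which are continuous on $S$ and of class $W^{1,4}$ on each component. We denote by $\|\D\sigma\|$ the least $\eta$ such that $|\D\sigma|\le\eta|du|$. Stable maps are connected and have arithmetic genus at most $g$.

\begin{lem}\label{cpt}
Let stable maps $u_n$ converge to $u:S\to W$. Let $\sigma_n$ be sections of the pull-backs of a Hermitian line bundle, with $|\sigma_n|\le1$ and $|\nabla^{0,1}\sigma_n|\le\mathrm{const}\,|du_n|$. Then a subsequence converges uniformly to a continuous section on $S$.
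\end{lem}

\begin{proof}
Away from the necks this follows from elliptic estimates. Given $\delta>0$, shorten a neck by a bounded amount to a cylinder $[-l_n,l_n]\times S^1$ on which $|du_n|\le\delta e^{-\mu(l_n-|s|)}$, with $\mu>0$ fixed \cite[\S4.7]{MS}. The Cauchy kernel of the cylinder is locally integrable and bounded at infinity. So in a trivialization $\sigma_n=h_n+O(\delta)$, with $h_n$ holomorphic and bounded. The oscillation of $h_n$ is exponentially small far from the ends.
\end{proof}

In type II, we say that a curve near $D$ \emph{has a double torus} if it contains with multiplicity two an embedded torus $T$ with $T\cdot\Delta=T\cdot\Delta_1=1$. The next statement is a uniform version of automatic transversality.

\begin{prop}\label{est}
There are a neighborhood $U$ of $(t_0,D)$ and a constant $C_0$ such that
\begin{equation}\label{sup}
\sup|\sigma|\le C_0\|\D\sigma\|
\end{equation}
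for every stable map with cycle in $U$, in each of the following cases:
\begin{itemize}
\item[(a)] $D$ has type I;
\item[(b)] $\sigma$ has a zero;
\item[(c)] $D$ has type II and the cycle has a double torus.
\end{itemize}
With $2C_0$ in place of $C_0$, the estimate also holds for all cycles sufficiently close to one as in {\rm(c)}.
\end{prop}

\begin{proof}
The last assertion follows from (c) and Lemma \ref{cpt}. Suppose that \eqref{sup} fails. Then there are stable maps with cycles tending to $D$ and sections with $\sup|\sigma_n|=1$ and $\|\D\sigma_n\|\to0$. In the limit we get $u:S\to W$ and a non-zero continuous solution of $\D\sigma=0$.

On a component covering $D_i$ with degree $d$, the bundle $u^*L$ has degree $d(1-c(D_i))\le0$. On a contracted component it has degree $0$. By the similarity principle, on each component $\sigma$ vanishes either identically or nowhere. As $S$ is connected, $\sigma$ vanishes nowhere. So all $c(D_i)=1$, and $|\sigma_n|$ is bounded from below. This settles (a) and (b).

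In case (c), the tori $T_n$ converge to $D_1$. Restrict $\sigma_n$ to the normalization $S_n$ of a component covering $T_n$. We may assume that the degree $d\le2$ of this covering is constant. By Lemma \ref{fano} there are two possibilities.

\step{$D_1$ is an embedded torus.} In the limit we obtain a non-zero solution on a covering of $D_1$ of degree at most two. Its invariant and anti-invariant parts are solutions. One of them is non-zero, hence vanishes nowhere; if it is the anti-invariant part, the covering is unramified. So for one of the four flat real line bundles $\chi$ with holonomy in $\{\pm1\}$, there is a section $\zeta$ of $K|_{D_1}\otimes\chi$ with $\D\zeta=0$ whose only singularity is a genuine simple pole at $x_1$.

The operator $\D$ is adjoint to the normal Cauchy--Riemann operator of $D_1$, see Step 2 below. By the residue theorem, the elements of the kernel of the normal operator twisted by $\chi$ take their values at $x_1$ in a real line. This kernel has real dimension at least $2$, as $D_1^2=1$. Two independent elements $v_1,v_2$ are pointwise independent on a dense open set. Indeed, if $v_2=hv_1$ on a disc with $h$ real, then $\bar\partial h=0$, so $h$ is constant, and unique continuation applies. Taking $x_1$ in these four dense open sets gives a contradiction.

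\step{$D_1$ is a sphere with one node.} Let $q,q'\in\cp^1$ be the preimages of the node. The product of $\sigma_n$ over the sheets of $S_n$ is a section of $L^{\otimes d}$ on $T_n$. Near the node $T_n$ is an annulus. So Lemma \ref{cpt} gives a section $\nu$ of $K^{\otimes d}$ on $\cp^1$ with $\nu(q)=\nu(q')$, without zeros, and with a pole of order $d$ at $x_1$. It satisfies $|\nabla^{0,1}\nu|\le d\sup|R|\,|\nu|$.

Hence $\nu$ is a constant multiple of $e^h\theta^d$, where $\theta$ is the meromorphic section of $K|_{\cp^1}\cong\mathcal O(-1)$ with divisor $-x_1$, and $h$ is bounded independently of $x_1$. But $|\theta(q)|/|\theta(q')|\to\infty$ as $x_1\to q$. Taking $x_1$ close to $q$ gives a contradiction.
\end{proof}

\begin{lem}\label{int}
For reduced curves $C$ near $D$, the integrals $\int_{C\cap\{|z|<r_0\}}|dz|/|z|$, taken in the induced metric, are uniformly bounded for a small fixed $r_0$.
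\end{lem}

\begin{proof}
Let $\mathsf A(r)$ be the area of $C\cap\{|z|<r\}$ and $\ell(r)$ the length of its boundary. By \eqref{dz} and the argument principle, the integral of $|\nabla|z||$ over the boundary is at most $r(2\pi m_i+O(\ell))$. The coarea formula and the Cauchy--Schwarz inequality give $\ell^2\le r\mathsf A'(2\pi m_i+O(\ell))$. Hence $\ell=O(\sqrt{r\mathsf A'}+r\mathsf A')$.

The area is bounded, and $\mathsf A=O(\ell^2)$ by the isoperimetric inequality. So $\mathsf A=O(r\mathsf A')$, and $\mathsf A=O(r^\gamma)$ for some $\gamma>0$. Summing over dyadic intervals, we bound $\int\ell\,dr/r=\int_C|\nabla|z||/|z|$. Finally $|dz|=O(|\nabla|z||+|z|)$ by \eqref{dz}.
\end{proof}

\subsection{The maximum principle}
For a curve $C$ near $D$, let $w_{i1},\dots,w_{im_i}$ be the coordinates of its points on $\Delta_i$. Put
\[
B_i=\sum_{j<l}\log|w_{ij}-w_{il}|,\qquad B^*=\sum_iB_i .
\]
In type I let $B=B^*$. In type II we leave one sheet free, and set
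\[
B=\sum_{i\ge2}B_i+\max_{n}\Bigl(\sum_{j<l,\ j,l\ne n}\log|w_{1j}-w_{1l}|
+\sum_{j\ne n}\bigl(\log|w_{1j}|+\re(bw_{1j})\bigr)\Bigr),
\]
where $b\in\mathbb C$ is a small parameter. These functions are continuous with values in $[-\infty,\infty)$. If $B^*$ is finite, then $C$ is reduced and $B$ is finite. By Sard's theorem and the generic choice of the discs, the curves which are tangent to $\Delta$ or have a singular point on $\Delta$ have codimension at least two in each stratum of (G2). In particular $B^*$ is finite on a dense subset of $Z\cap U$.

\begin{lem}\label{bar}
If $U$ is small and $B(C)$ is finite, then $C$ is reduced or has a double torus.
\end{lem}

\begin{proof}
A multiple component $T$ can occur only in type II. It has multiplicity two and $T\cdot\Delta=T\cdot\Delta_1=1$, so it is close to $D_1$. If $D_1$ is an embedded torus, so is $T$. If $D_1$ is rational, then $T\ne R_t$, because $T$ meets $\Delta_1$ at a point with $w\ne0$. So $T$ is not rational, and Lemma \ref{fano} applies.
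\end{proof}

Choose a compact neighborhood $I\times\mathcal K\subset U$ of $(t_0,D)$. By compactness there are finitely many $2$-forms $\alpha_1,\dots,\alpha_r$ such that
\[
\Phi(C)=\sum_l\Bigl(\int_C\alpha_l-\int_D\alpha_l\Bigr)^2
\]
is at least $1$ on $Z\cap(I\times\partial\mathcal K)$. For $a>0$, $\eps>0$, $\eps'\ge0$ and a $2$-form $\alpha_0$ with $\|\alpha_0\|_{C^1}\le1$, consider the following function on $Z\cap(I\times\mathcal K)$:
\[
\Lambda(t,C)=a(t-t_0)-\Phi(C)-\int_C\alpha_0+\eps B(C)+\eps'B^*(C).
\]
The last term is omitted when $\eps'=0$.

\begin{prop}\label{max}
Fix $\eps,\eps'$ and let $(a,\alpha_0,b)$ be generic. Suppose that $\Lambda$ has a finite local maximum at a point $(t,C)\in Z^\circ$ interior to $I\times\mathcal K$. Then there are a stable map $u$ with cycle $C$ and a section $\sigma$ of $u^*L$ such that
\[
\|\D\sigma\|\le C_1,\qquad a\le C_1\sup|\sigma| .
\]
Here $C_1$ is independent of $(t,C)$ and of $a,\alpha_0,b,\eps,\eps'$. If $D$ has type II and $\eps'=0$, then $\sigma$ has a zero.
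\end{prop}

\begin{proof}
Let $f:\tilde S\to X$ be the normalization of $C$. By (D2), $(t,f)$ is a local maximum of $\Lambda$ on its manifold $M$.

\step{Step 1. General position.} Mark the intersection points with $\Delta$ on which $\Lambda$ depends. These are all of them, except that in type II with $\eps'=0$ we omit the one singled out by the maximum in $B$. At most one marked point $p$ is a non-transversal intersection, and its multiplicity is then two. Since the discs are generic, the maps in $M$ with marked points on $\Delta$ form, near our point, a manifold $N$ of the same dimension as $M$. Keeping the marking gives a smooth function on $N$ which does not exceed $\Lambda$ and agrees with it at our point. So our point is critical for this function.

Consider the tangent vectors to $N$ which annihilate the differentials of $t$, of all the integrals $\int\alpha_0$, and of the sum multiplied by $b$. For such a vector $\dot t=0$, and the variation of $f$ is tangent to $C$. So it has the form $df(V)$, where the poles of the vector field $V$ are bounded by the zeros of $df$. Modulo reparameterization these variations form a space of real dimension at most $2\kappa$, cf.\ \cite{IS}.

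The motion of $p$ does not raise this bound. If $df(p)\ne0$, it changes $w$. If $df(p)=0$, it adds two dimensions, but the condition $f(p)\in\Delta$ removes the pole of $V$ at $p$. Thus being critical at a given point imposes at least $\dim N-2\kappa$ independent conditions on $(a,\alpha_0,b)$. By Sard's theorem, for generic parameters there is no critical point on a stratum of codimension greater than $2\kappa$. Hence $C$ has only nodes and ordinary cusps, and it meets $\Delta$ transversally at smooth points.

\step{Step 2. The multiplier.} Let $\mathcal P(\dot t,\xi,\dot\jmath)$ be the linearized Cauchy--Riemann operator, where $\xi$ varies the map and $\dot\jmath$ the complex structure $j$ of $\tilde S$. It is surjective by (G1). We have
\[
d\Lambda(\dot t,\xi)=a\dot t+\sum\theta_n(\xi(p_n))-\int f^*\iota_\xi d\alpha .
\]
Here $\theta_n$ are covectors at the marked points $p_n$, and $\alpha$ is a combination of $\alpha_0,\dots,\alpha_r$ with bounded coefficients. This functional vanishes on $\ker\mathcal P$. So it equals $\re\int\psi\wedge\mathcal P$ for a $(1,0)$-form $\psi$ with values in the complex dual of $f^*TX$. By elliptic regularity $\psi$ is smooth, apart from at most simple poles at the marked points. Varying $j$ shows that $\psi$ annihilates $df$. Therefore
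\[
\psi=\zeta(df,\cdot)
\]
for a section $\zeta$ of $f^*K$ with at most simple poles at the marked points and at the cusps.

On a small embedded piece of $C$, extend $\zeta$ to a $(2,0)$-form $\Theta$. Since $f^*\Theta(v,jv)=2\Theta(df(v),\bar\partial f(jv))$, the first variation of $\int f^*\Theta$ is $\int\psi\wedge\mathcal P(0,\xi,0)$. It is also $\int f^*\iota_\xi d\Theta$. Hence $f^*\iota_\xi\, d(\re\Theta+\alpha)=0$ for all $\xi$, that is,
\begin{equation}\label{eq}
\D\zeta=-f^*e,\qquad\text{where }\re e=d\alpha .
\end{equation}

Varying $t$ gives $a=O\bigl(\int_C|\zeta(v,\dot Jv)|\bigr)$, where $v$ is a unit tangent vector. The discs are holomorphic for all $t$, so $\dot J$ preserves $T\Delta$. Near $\Delta$ the integrand is therefore $O(|z\zeta|(1+|dz|/|z|))$. With $\sigma$ the section of $f^*L$ corresponding to $\zeta$, Lemma \ref{int} gives
\begin{equation}\label{a}
a=O(\sup|\sigma|).
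\end{equation}

We shall also use Green's formula on the complement $S'$ of some small discs in $\tilde S$ which contain no marked points:
\begin{equation}\label{green}
d\Lambda(\dot t,\xi)=\re\int_{S'}\psi\wedge\mathcal P(\dot t,\xi,\dot\jmath)\pm\re\oint_{\partial S'}\psi(\xi)+O\bigl(|\dot t|\operatorname{area}(\tilde S\setminus S')\bigr).
\end{equation}
Here the integral in $d\Lambda$ is taken over $S'$. Subtracting an exact form, we may assume that $\alpha$ vanishes at the singular points of $C$.

\step{Step 3. There are no poles at the cusps.} This step adapts the saddle point argument of \cite[Section 4]{Sh1}. In suitable coordinates a cusp has the form $f(s)=s^2e_1+s^3e_2+O(|s|^4)$, with $e_1,e_2$ a complex basis. The $3$-jet is holomorphic because $\bar\partial f=O(|f||df|)$.

For $v\in\mathbb C$ let $V$ be the vector field $(v/s)\partial_s$, cut off outside a small disc. Then $df(V)$ is smooth and defines a tangent vector to $M$. Take a path $(t_\tau,j_\tau,f_\tau)$ in $M$ with this velocity and with $j_\tau=j$ near the cusp. Away from $s=0$, compare it with the reparameterization of $f$ by the flow of $V$. The two paths of solutions agree to first order. So the difference of their second derivatives lies in the kernel of $\mathcal P$. Its map component is
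\[
\eta=-3v^2s^{-1}e_2+O(1).
\]
The reparameterization does not change $\Lambda$, apart from a boundary term on $\{|s|=r\}$ whose second derivative is $O(r^2)$. Hence \eqref{green} gives, as $r\to0$,
\[
\frac{d^2\Lambda}{d\tau^2}\Big|_{\tau=0}=\pm\re\bigl(6\pi i\,v^2\,\psi_0(e_2)\bigr),
\]
where $\psi_0\,ds$ is the value of $\psi$ at $s=0$. At a maximum this is non-positive for all $v$, so $\psi_0(e_2)=0$. Also $\psi_0(e_1)=0$, because $\psi$ annihilates $df$. Thus $\zeta$ is bounded near the cusp, and by \eqref{eq} it is of class $W^{1,4}$ there.

\step{Step 4. Continuity at the smoothed nodes.} Near a smoothed node of $C$, choose holomorphic coordinates $x,y$ on the two branches, and coordinates $(z_1,z_2)$ on $X$ in which the branches are $(x,0)$ and $(0,y)$. Let $\zeta_1\,dz_1\wedge dz_2$ and $\zeta_2\,dz_1\wedge dz_2$ be the two values of $\zeta$ at the node.

For small $\lambda\in\mathbb C$, replace the node by the annulus $\{xy=\lambda\}$ with the metric induced from $\mathbb C^2$. Map it by $(x,y)$, and cut off the terms $\lambda/x$ and $\lambda/y$ at a fixed radius. On the half $|x|\ge|\lambda|^{1/2}$ the error in the Cauchy--Riemann equation is $O(|\lambda/x|)$. So the $L^4$-norm of the total error is $O(|\lambda|^{3/4})$.

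The linearized operator of the nodal curve is surjective, by (G1) and the transversality of the branches. Hence the glued operators have uniformly bounded right inverses \cite[\S3.5]{Sik}. We obtain an exact solution after corrections of $t$, of $j$ away from the neck, and of the map in $W^{1,4}$, all of size $O(|\lambda|^{3/4})$. By (D3) it gives a point $(t_\lambda,C_\lambda)\in Z^\circ$.

Let $S'$ be the complement of the discs $|x|<|\lambda|^{1/2}$ and $|y|<|\lambda|^{1/2}$. On $S'$ the new map differs from $f$ by a vector field $\xi$. Near the node $\xi$ equals $(0,\lambda/x)+h$ or $(\lambda/y,0)+h$, with $\|h\|_{W^{1,4}}=O(|\lambda|^{3/4})$. The non-linear terms of the equation, paired with $\psi$, contribute
\[
O\Bigl(|\lambda|^{3/2}+\int_{S'}|\xi|(|\xi|+|\nabla\xi|)\Bigr)=O(|\lambda|^{3/2}).
\]
Since $\alpha$ vanishes at the node, the non-linear terms of $\Lambda$ and the two removed discs contribute $O(|\lambda|^{3/2})$ as well. On the two boundary circles $\psi$ equals $\zeta_1\,dx\otimes dz_2$ and $-\zeta_2\,dy\otimes dz_1$, up to $O(|\lambda|^{1/2})$. So \eqref{green} gives
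\[
\Lambda(t_\lambda,C_\lambda)-\Lambda(t,C)=\pm\re\bigl(2\pi i(\zeta_1-\zeta_2)\lambda\bigr)+O(|\lambda|^{5/4}).
\]
At a maximum this forces $\zeta_1=\zeta_2$.

\step{Conclusion.} Glue $\tilde S$ at the smoothed nodes of $C$. The result is connected, because $\Sigma$ is irreducible, and $\sigma$ is continuous on it. The inequalities follow from \eqref{eq} and \eqref{a}. At an unmarked point of $f^{-1}(\Delta)$ the section $\zeta$ is smooth, so $\sigma$ vanishes there.
\end{proof}

\subsection{Proof of Theorem \ref{cont}}
We show that for small $\tau>0$ the set $Z$ contains a reduced curve at the time $t_1=\min(t_0+\tau,1)$. Applied to a point of $Z$ with maximal $t_0$, this proves the theorem.

Fix $a>2C_0C_1^2+1$. Then fix $\tau<t_0$ with $a\tau<1/4$ and $[t_0-\tau,t_1]\subset I$. We maximize $\Lambda$, with $\eps'=0$, over the compact set $Z\cap([t_0-\tau,t_1]\times\mathcal K)$. Take $\eps$ and $\alpha_0$ small, and perturb $(a,\alpha_0,b)$ to be generic. Since $B$ is finite at points arbitrarily close to $(t_0,D)$, the maximum exceeds $-a\tau/2$. So it is attained neither on $\partial\mathcal K$ nor at $t=t_0-\tau$.

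Suppose that it is attained at a reduced curve. If $t<t_1$, Proposition \ref{max} and case (a) or (b) of Proposition \ref{est} give $a\le C_0C_1^2$, which is false. So $t=t_1$.

Otherwise every maximizer has a double torus, by Lemma \ref{bar}. Now take $\eps'>0$ small, and perturb the other parameters very slightly to be generic again. The new maximizers are reduced. As $B^*$ is finite on a dense set, they approach the set of old maximizers when $\eps'\to0$. If a new maximizer had $t<t_1$, Proposition \ref{max} and the last assertion of Proposition \ref{est} would give $a\le2C_0C_1^2$. So again $t=t_1$. \qed

\section{Degeneration of algebraic curves}

\subsection{Severi varieties}
In this section $X$ carries the structure $J_1$. Let $V_g(A)\subset|A|$ be the locus of integral curves of geometric genus $g$, and put $N=c(A)+g-1$. We use the following standard consequences of the deformation theory of maps, see \cite[\S2]{CH} and \cite{Va}.
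\begin{itemize}
\item[(A1)] Every component of $V_g(A)$ has dimension $N$, and its general member is immersed. For $c(A)=1$ the latter uses that $X$ is general.
\item[(A2)] Let $E\in|-K|$ be smooth. Consider a family of integral curves $\ne E$ of genus $h$ with at most $n$ branches meeting $E$ outside a fixed finite set. Its dimension is at most $h+\max(n-1,0)$.
\item[(A3)] The normalizations of two distinct integral curves, glued at an intersection point, deform to the normalization of an integral curve.
\end{itemize}
For (A2), contraction with a $2$-form having a pole along $E$ turns tangent vectors of the family into $1$-forms with at most $n$ simple poles. For (A3), the space of stable maps has dimension at least $N$, while the reducible maps nearby form a family of dimension $N-1$.

Let $Y$ be a component of $V_g(A)$ with $g\ge2$. Let $\sum_{j=1}^r m_jC_j$ be the general member of an $(N-1)$-dimensional subvariety of $\overline Y\setminus V_g(A)$, and let $h_j$ be the genus of $C_j$. By (A1),
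\[
\sum(m_j-1)c(C_j)+(r-1)+\Bigl(g-\sum h_j\Bigr)\le1 .
\]
Curves with $c=1$ have genus at most one. So there are only two kinds of such \emph{boundary divisors}: integral curves of genus $g-1$, and reduced curves $C_1+C_2$ with $h_1+h_2=g$. The next lemma produces a boundary divisor from a single limit, which may be far from reduced.

\begin{lem}\label{pure}
Let $u:S\to X$ be a stable limit of normalizations of members of $Y$. Assume that $\pi_1(S)\to\pi_1(u(S))$ is injective, and that the dual graph of some connected finite unramified covering $S'$ of $S$ has a cycle. Then $Y$ has a boundary divisor. If one can take $S'=S$, it has one of the first kind.
\end{lem}

\begin{proof}
Let $Y^\circ\subset Y$ be a smooth dense open set over which the normalizations form a smooth family. Normalize the closure of $\{(C,x):C\in Y^\circ,\ x\in C\}$ in $\overline Y\times X$. Lift to this variety an arc from $Y^\circ$ with stable limit $u$. Let $\mathcal B$ be a small connected neighborhood of the end of the arc. The part $\mathcal B^\circ$ where $C\in Y^\circ$ and $x$ is a smooth point of $C$ is connected.

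The curves in $\mathcal B$ lie in a regular neighborhood $W$ of $u(S)$, and $x$ stays in a ball. So the monodromy over $\mathcal B^\circ$ on $\pi_1(\tilde C,x)$ commutes with the composition
\[
\pi_1(\tilde C,x)\twoheadrightarrow\pi_1(S)\hookrightarrow\pi_1(W).
\]
It therefore induces the identity on $\pi_1(S)$. Thus the coverings $C'\to\tilde C$ induced from $S'$ form a family, and the monodromy is trivial on $H_1(S')=H_1(C')/V$. Here $V$ is the lattice of vanishing cycles, which is non-zero by assumption. By duality the monodromy is also trivial on $V^\perp$.

Choose a symplectic basis $a_i,b_i$ of $H_1(C')$ with $a_1\in V\subset\langle a_i\rangle$. The monodromy fixes the $a_i$ and changes $b_1$ by elements of $V$. If $(\tau_{ij})$ is the period matrix, then $q=\exp(2\pi i\tau_{11})$ is a holomorphic function on $\mathcal B^\circ$ with $0<|q|<1$. It extends to $\mathcal B$ by normality.

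By the Picard--Lefschetz formula, $q$ vanishes at the end of our arc, and it can vanish only where a stable limit of $C'$ has a cycle in its dual graph. So the zero divisor of $q$ projects to a subset of $\overline Y\setminus V_g(A)$ of dimension $N-1$. If $S'=S$, its members have $\sum h_j<g$.
\end{proof}

\subsection{Lowering the genus}

\begin{prop}\label{lower}
For $g\ge1$, the closure of every component $Y$ of $V_g(A)$ contains a component of $V_{g-1}(A)$.
\end{prop}

\begin{proof}
We use induction on $c=c(A)$. For $c=1$, the closure of $Y$ is the anticanonical pencil, which has nodal members.

Let $c\ge2$. In the manner of Caporaso and Harris \cite{CH}, we force a fixed curve to split off. Fix a smooth $E\in|-K|$. By (A2), the fibers of the restriction map from $Y$ to the $(c-1)$-dimensional linear system $|\mathcal O_E(A)|$ have dimension at most $g$. So this map is dominant. A general $C\in Y$ therefore cuts a reduced divisor $\beta$ on $E$, no proper non-zero part of which is cut by a curve in $X$.

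Let $Y_\beta$ be the closure of a component of the fiber through $C$. It has dimension $g$. Its members which do not contain $E$ are integral. Those which contain $E$ form a hyperplane section, of dimension $g-1$.

\step{Case $g=1$.} The $j$-invariant varies in $|-K|$. So we may assume that $E$ is not isogenous to the normalization of a very general $C\in Y$. At a member of $Y_\beta$ containing $E$, the stable limit has an elliptic component covering $E$. Hence $j$ is non-constant on the curve $Y_\beta$, and it has a pole at a member which does not contain $E$. This member is integral and rational. Varying $\beta$ gives a family of dimension $c-1$ in $V_0(A)$.

\step{Case $g\ge2$.} Let $D$ be general in a component of the hyperplane section, and let $u:S\to X$ be a stable limit over $D$ along $Y_\beta$. Let $T_i$ be the non-contracted connected components of $u^{-1}(E)$; they have $p_a(T_i)\ge1$. Let $P$ run over the connected components of the closure of $S\setminus\bigcup T_i$. Call the points of $P\cap\bigcup T_i$ \emph{necks}, and let $n_P$ be their number. Then
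\begin{equation}\label{genus}
g-1=\sum_i(p_a(T_i)-1)+\sum_P(p_a(P)+n_P-1).
\end{equation}

The other connected components of $u^{-1}(E)$ are limits of points of $\beta$, with the correct multiplicities. So every non-contracted component of $P$ carries a neck, for otherwise it would cut a proper part of $\beta$. If it has genus $h$ and $n$ necks, then by (A2) its image moves in dimension at most $h+n-1$. But $D$ moves in dimension $g-1$. Comparison with \eqref{genus} shows the following.
\begin{itemize}
\item Each $T_i$ is an unramified covering of $E$ with contracted rational trees attached.
\item Each $P$ is smooth and irreducible.
\item Unless $P$ is a rational curve with one neck, it is the only component over its image, it has the same genus as its image, and its necks lie over distinct branches of the image.
\end{itemize}

The rational curves with one neck and the contracted trees do not affect $\pi_1(S)$. Remove the former and collapse the latter. Regard the resulting curve and $u(S)$ as graphs of spaces, with vertices the normalized components and the singular points, and with edges the branches. The map is injective on vertex groups. At each singular point, distinct branches go to distinct branches. On each component, distinct attaching points either lie over distinct branches or are distinct points of an unramified covering of $E$. So reduced words go to reduced words, and $\pi_1(S)\to\pi_1(u(S))$ is injective.

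Since $g\ge2$, either the dual graph of $S$ has a cycle, or $S$ has two components of positive genus. In the latter case a double covering which is non-trivial on both has a cycle. By Lemma \ref{pure}, $Y$ has a boundary divisor.

If the divisor is of the first kind, we are done. Otherwise its general member is $C_1+C_2$, where by (A1) the $C_j$ are independent general members of Severi varieties. The stable limit consists of the two normalizations glued at one point. Say $h_1\ge1$. By induction we can specialize $C_1$ to an integral immersed curve $C_1'$ of genus $h_1-1$. We may assume $C_1'\ne C_2$, because either $C_1'$ moves or $h_2\ge1$.

An elliptic tail cannot form on a smooth branch. So the stable limit over $C_1'$ is irreducible with one node. The resulting stable limit over $C_1'+C_2$ has a cycle, is birational onto its image, and contracts only rational trees. It is therefore injective on $\pi_1$, and Lemma \ref{pure} gives a boundary divisor of the first kind.
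\end{proof}

\section{Application to the symplectic isotopy problem}

\subsection{Reduction to nodal spheres}

\begin{prop}\label{sphere}
An irreducible nodal symplectic surface $\Sigma$ of genus $g$ with $c(\Sigma)>0$ is isotopic to the smoothing of $g$ nodes of a nodal symplectic sphere.
\end{prop}

\begin{proof}
Let $g\ge1$. It suffices to find a degeneration of $\Sigma$ whose components have total genus less than $g$. Indeed, one of its smoothed nodes is then non-separating. Leaving that node unsmoothed gives an irreducible surface of genus $g-1$, and we conclude by induction.

Theorem \ref{cont} gives an algebraic degeneration $D=\sum D_j$. By (D2) we may take each $D_j$ general in its component of the Severi variety. If the total genus is $g$, let $D_1$ have positive genus.

Suppose first that $c(D_1)=1$ and $D\ne D_1$. Then $D_1$ is a general member of the anticanonical pencil, so it is transversal to every branch of the other components. Some smoothed node joins it to another component. By (A3) and (D3) we may merge the two.

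So we may assume that $D=D_1$ or $c(D_1)\ge2$. By Proposition \ref{lower}, $D_1$ specializes to an integral curve $D_1'$ of smaller genus. If $c(D_1)\ge2$, then $D_1'$ moves and can be chosen different from the other $D_j$. Now (D1) applies to $D_1'+\sum_{j\ge2}D_j$.
\end{proof}

\begin{prop}\label{zero}
Two nodal symplectic spheres in a class $A$ with $c(A)>0$ are isotopic.
\end{prop}

\begin{proof}
We argue as in \cite{Ba,Sh2}. After a small isotopy, choose $c(A)-1$ points on the sphere which are in general position for $J_1$, and take a generic path $J_t$. An irreducible rational $J_t$-curve $C$ passes through at most $c(C)-1$ of the points. By Lemma \ref{fano}, no reducible or multiple limit can then occur. For $t<1$ the spheres through the points are nodal by genericity, and regular by \cite{HLS}. So our sphere is isotopic to $D^\dag$ for some $D\in V_0(A)$.

By Testa's theorem \cite{Te}, $V_0(A)$ is irreducible, unless $K^2=1$ and $A=-K$. In that case it consists of twelve nodal curves. A del Pezzo surface of degree one has an equation
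\[
y^2=x^3+a_2x^2+a_4x+a_6,
\]
with binary forms $a_i(s,t)$ of degree $i$, and the anticanonical curves are $s:t=\mathrm{const}$. Two given singular members can be placed at $s=0$ and $t=0$, with their singular points at $x=0$. This amounts to the linear condition that $st$ divides $a_4$ and $a_6$. So the monodromy is doubly transitive on the twelve curves.

Consequently any two of them can be made to converge to one cuspidal curve, along a path of smooth del Pezzo surfaces. The K\"ahler cone is constant along the path. By Moser's theorem the path becomes a path of $\omega$-compatible complex structures on $X$. Both curves are then isotopic to the maximal nodal deformation of the cuspidal curve.
\end{proof}

\subsection{Proof of Main Theorem}
By Propositions \ref{sphere} and \ref{zero}, it suffices to find one nodal sphere in the class $A$ all of whose smoothings at $g$ nodes are isotopic. Such a sphere has $p_a(A)$ nodes, so we may assume $p_a(A)\ge2$. The class $A$ contains an integral algebraic curve and is nef.

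\begin{lem}\label{class}
Unless $K^2=1$ and $A$ is $-2K$ or $-3K$, we can write $A=F+A'$ with $F\cdot A'>0$. Here $A'$ contains an integral rational curve, and $F$ is the fiber class of a conic bundle or the pull-back of a line in $\cp^2$.
\end{lem}

\begin{proof}
This is clear on $S^2\times S^2$. On a blow-up of $\cp^2$, a suitable choice of the blow-down gives $A=dH-\sum m_iE_i$ with $m_1\ge m_2\ge\dots\ge0$ and $d\ge m_1+m_2+m_3$. So $A$ is a sum of classes from the list
\[
H,\quad F=H-E_1,\quad 2H-E_1-E_2,\quad H_j=3H-E_1-\dots-E_j\quad(3\le j\le k).
\]
Each of these contains more than one integral rational curve. Adding them one at a time by (A3), we see that every nef class of positive square contains an integral rational curve.

The case $A=dH$ is clear. In the other cases we claim that $A-F$ is nef or exceptional. It is nef if one of the summands is $F$, $2H-E_1-E_2$, or $H_j$ with $j\le5$. If not, take the first of $H$, $H_6$, $H_7+H_8$ which occurs in the sum. It equals $F+G$ with $G$ exceptional, and $G$ has positive intersection with each $H_j$ among the remaining summands. So $A-F$ is $G$ or is nef. There remain $pH_7$ with $p\ge2$ and $qH_8$ with $q\ge4$. For these, note that $2H_7-F$ and $4H_8-F$ are fiber classes of conic bundles.

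Finally, if $A-F$ is nef of square zero, it is a multiple $mF'$ of another fiber class. Then we write $A=F'+(F+(m-1)F')$.
\end{proof}

\step{General case.} Take a pencil in $|F|$ and an integral rational curve $C'$ in $A'$ missing its base locus. Put $n=F\cdot A'$. Perturb the normalization of $C'$ holomorphically near its singular points and its tangencies with the pencil, and cut off the perturbation. Then $C'$ becomes a nodal symplectic sphere meeting the members of the pencil positively. Its nodes and its simple tangencies lie on distinct smooth members.

Let $F_z$ be a general member, meeting $C'$ at $e_1,\dots,e_n$. Smoothing $C'\cup F_z$ at $e_1$ gives a nodal sphere in the class $A$. Loops in $z$ fix the nodes of $C'$. They permute the $e_i$ by a transitive group generated by transpositions, hence by the full symmetric group. So isotopies of our sphere realize all permutations of $e_2,\dots,e_n$.

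Given a node $l$ of $C'$, move $F_z$ close to $l$ so that $e_1$ and $e_2$ lie on its two branches. We now use the classical move at a triple point, cf.\ \cite{Ha}. After $e_1$ is smoothed, the local picture is a hyperbola $xy=\lambda$ and a line $x+y=\mu$, meeting at $l$ and $e_2$. A loop of $\mu$ around $2\sqrt\lambda$ exchanges these two nodes. So isotopies realize every permutation of the nodes of the sphere, and all its smoothings at $g$ nodes are isotopic.

\step{The classes $-2K$ and $-3K$ in degree one.} Make $\omega$ K\"ahler for the smooth del Pezzo surface $y^2=x^3+s(s^5+t^5)$. The curves $x=-s^2$ and $y=s^3$ lie in these two classes and are rational. Each has one singular point, of type $A_4$ and $E_8$ respectively. We take their maximal nodal deformations as our spheres.

In the versal deformation of either singularity, the curves with a given number of nodes form a connected locus. This is classical: in the root systems $A_4$ and $E_8$, the parabolic subsystems of type $jA_1$ are conjugate for each $j$. It is also a case of \cite[Theorem 3.1]{LLS}. Cutting off the local deformations gives the required isotopies. \qed

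\begin{rem}
For irrational ruled surfaces the conjecture must take the fundamental group into account. Let $\pi_i:T_i\to T$, $i=0,1$, be different unramified double coverings of an elliptic curve, and let $\phi_i:T_i\to\cp^1$ have degree three. After a small perturbation, the maps $(\pi_i,\phi_i)$ give homologous nodal symplectic tori in $T\times\cp^1$ with $c_1=6$. Their normalizations have different images in $\pi_1(T)$, so they are not isotopic.
\end{rem}

\end{document}
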